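\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\let\div\relax
\DeclareMathOperator{\div}{div}

\title[Singularities Modeled on K\"ahler Shrinkers]{Closed Ricci Flows with Singularities Modeled on Arbitrary K\"ahler--Ricci Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

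\begin{document}

\begin{abstract}
We prove that every complete, noncompact, nonflat, shrinking gradient K\"ahler--Ricci soliton models a finite-time singularity of the K\"ahler--Ricci flow on a smooth projective variety.
Nothing is assumed about the curvature of the soliton or about its geometry at infinity.
The rescaled flow converges at a polynomial rate in a holomorphic gauge, and the singularity persists under all $C^0$-small changes of the initial K\"ahler potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ricci flow deforms a Riemannian metric according to
$$\partial_t g=-2Rc.$$
Its simplest singular solutions come from shrinking gradient Ricci solitons, or \emph{shrinkers}. These are complete Riemannian manifolds $(M,\ol g)$ with a function $f$ such that
$$Rc+\nabla^2f=\tfrac12\ol g .$$
If $\phi_s$ denotes the flow of $\nabla f$, then
\begin{equation}\label{selfsimilar}
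\ol g(t)\doteqdot|t|\,\phi_\tau^*\ol g,\qquad \tau\doteqdot-\log|t|,
\end{equation}
is a Ricci flow for $t<0$. Type I singularities of closed Ricci flows blow up to shrinkers \cite{Naber10,EMT11}, and so do all finite-time singularities if one admits singular limits \cite{Bamler20}.

Whether every shrinker arises in this way is a separate matter. A compact shrinker is its own singularity model. A noncompact one has to be truncated and closed up, and the resulting flow may drift away from the soliton or become singular too early near the truncation. Stolarski \cite{Stolarski} took up this realization problem and solved it for asymptotically conical shrinkers. For these, $\ol g(t)$ stays smooth up to $t=0$ outside a compact set, so pseudolocality protects the region where the soliton is closed up. For other shrinkers the singular set of $\ol g(t)$ can extend to infinity, and then every truncation cuts through it. This already happens for the K\"ahler shrinker of \cite{BCCD24}. On a general shrinker one does not even have a curvature bound to work with.

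We solve the realization problem for all K\"ahler shrinkers.

\begin{thm}\label{Main Thm}
Let $(M,J,\ol g,f)$ be a smooth, complete, connected, shrinking gradient K\"ahler--Ricci soliton that is neither compact nor flat.
Then there are a smooth projective variety $\cl M$ and a K\"ahler--Ricci flow $\{G(t)\}_{t\in[t_0,0)}$ on $\cl M$ that becomes singular at $t=0$ and has the following property. Given $t_j\nearrow0$ and $p_\infty\in M$, there are $p_j\in\cl M$ such that
$$\left(\cl M,\ |t_j|^{-1}G(|t_j|t),\ p_j\right)\longrightarrow(M,\ol g(t),p_\infty)$$
in the pointed Cheeger--Gromov sense.

More precisely, there are $\gamma>0$, an open set $U\subset\cl M$, and maps $\Phi_t:U\to M$ such that:
\begin{enumerate}
\item each $\Phi_t$ is a biholomorphism onto its image,
\item each compact $K\subset M$ lies in $\Phi_t(U)$ for all $t$ close to $0$,
\item for each compact $K\subset M$ and $k\in\mathbb N$,
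$$\left\|\,|t|^{-1}(\Phi_t^{-1})^*G(t)-\ol g\,\right\|_{C^k(K)}=O(|t|^\gamma)\qquad\text{as }t\nearrow0,$$
\item for a certain morphism $\Pi:\cl M\to\PP^N$, the curvature of $G(t)$ stays bounded near every point that is isolated in its fiber.
\end{enumerate}
Finally, let $\omega(t_0)$ be the K\"ahler form of $G(t_0)$. There is $\eta>0$ such that these conclusions also hold, with suitable maps $\Phi_t$, for the flow starting from any K\"ahler form $\omega(t_0)+\ddb\psi$ with $\sup|\psi|<\eta$.
\end{thm}

Thus a K\"ahler shrinker gains no additional property from being a singularity model, and classifying the smooth shrinking singularity models of the compact K\"ahler--Ricci flow is the same problem as classifying all nonflat complete K\"ahler shrinkers.
Unlike in \cite{Stolarski}, the singular set is not confined to $U$ in general, and we do not assert a type I bound on $\cl M$. Such a bound would force $M$ to have bounded curvature.

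Previously, K\"ahler shrinkers had been realized under conical asymptotics or in special cases. The solitons of \cite{FIK03} were obtained as blow-ups of symmetric flows in \cite{Maximo14,GuoSong16}, and the soliton of \cite{BCCD24} was discovered as a blow-up of a flow on a toric surface. For the now complete picture on surfaces, see \cite{CCHZ26} and its references. Kim--Ozuch \cite{KimOzuch26} show that the four-dimensional blowdown soliton forms from an open set of Riemannian metrics, by a method that applies to linearly stable asymptotically conical shrinkers; see also \cite{Shin26}. Chen--Hallgren--Lavoyer \cite{CHL26} prove convergence at the level of potentials for K\"ahler--Ricci flows that are holomorphically approximated by an asymptotically conical shrinker. For compact shrinkers, convergence results of this kind go back to Tian--Zhu \cite{TianZhu07}.

Our starting point is the theorem of Sun--Zhang \cite{SZ24} that every K\"ahler shrinker is a Fano fibration over an affine cone; see \cite{HallgrenZhang26} for singular tangent flows. The asymptotically conical case is the one in which this fibration resolves a cone with smooth link \cite{CDS24,ConlonDeruelle26}. Theorem \ref{Main Thm} also covers contractions of fiber type and birational contractions with noncompact exceptional locus. Its last assertion agrees with the conjecture of \cite{SZ24} that tangent flows are determined by the germ of the contraction. It is natural to fix the K\"ahler class there, since variations of the class can be linearly unstable \cite{NaffOzuch25}.

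Together with \cite{Stolarski}, the theorem has a purely Riemannian consequence.

\begin{cor}\label{Main Cor}
Let $(M,\ol g,f)$ be a complete, simply connected, nonflat shrinker. Suppose that each nonflat, noncompact, irreducible de Rham factor $M_i$ is asymptotically conical or has holonomy different from $SO(\dim M_i)$. Then some Ricci flow on a closed manifold has a singularity modeled on $M$, in the Cheeger--Gromov sense of Theorem \ref{Main Thm}.
\end{cor}

For simply connected shrinkers, the realization problem is therefore reduced to irreducible ones that have full holonomy and are not asymptotically conical. We do not treat that case, and we know of no noncompact example of it.

Section \ref{Sect Prelims} collects facts about K\"ahler shrinkers that hold without curvature assumptions. Section \ref{Sect Strategy} explains the proof and states the local regularity theorem on which it rests. The manifold $\cl M$ and the initial metric are set up in Section \ref{Sect Setup}. Section \ref{Sect Barriers} constructs barriers that are valid up to the singular time, Section \ref{Sect Improve} proves the local regularity theorem, and Section \ref{Sect Proof} deduces Theorem \ref{Main Thm} and Corollary \ref{Main Cor}. Appendix \ref{App Closing} contains the algebraic construction of $\cl M$, Appendix \ref{App Interior} the interior estimates, and Appendix \ref{App Constants} the order in which the constants are chosen.

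\section{Preliminaries on K\"ahler Shrinking Solitons}\label{Sect Prelims}

\begin{assumption}\label{Assume}
From now on, except in the proof of Corollary \ref{Main Cor}, $(M,J,\ol g)$ is a complete, connected, noncompact, nonflat K\"ahler manifold of complex dimension $n$, and
$$Rc+\nabla^2f=\tfrac12\ol g,\qquad R+|\nabla f|^2=f .$$
Unless stated otherwise, $C$ and $c$ are positive constants that depend only on these data and on the embedding fixed in Theorem \ref{Thm SZ}.
\end{assumption}

The scalar curvature is positive \cite{Chen09,PRS11}. The function $f$ is proper, and $\int_Mf^\kappa e^{-f}dV<\infty$ for all $\kappa\ge0$ \cite{CaoZhou10}. Writing $\Delta_f=\Delta-\nabla_{\nabla f}$, we obtain
\begin{equation}\label{f facts}
\inf_Mf>0,\qquad|\nabla f|^2\le f,\qquad\Delta_ff=n-f .
\end{equation}
In particular the flow $\phi_s$ of $\nabla f$ exists for all $s\in\R$, and
\begin{equation}\label{f flow}
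f\le f\circ\phi_s\le e^sf\qquad\text{for }s\ge0 .
\end{equation}
Since $\nabla^2f$ is $J$-invariant, $\nabla f$ is real holomorphic and $\xi\doteqdot J\nabla f$ is a Killing field that preserves $f$.

We normalize the K\"ahler form of a metric $g$ as $\omega=\frac12g(J\cdot,\cdot)$. Ricci flow then reads $\partial_t\omega=-\Ric(\omega)$, and
$$\tr_\omega\ddb v=\Delta_gv,\qquad\tr_\omega(i\partial v\wedge\bar\partial v)=|\nabla v|_g^2$$
for real functions $v$. For a volume form $\Omega$ let $\Ric(\Omega)=-\ddb\log\Omega$. The volume form $\ol\Omega\doteqdot e^{-f}\ol\omega^n$ satisfies
\begin{equation}\label{Omega}
\Ric(\ol\Omega)=\ol\omega,\qquad\cl L_{\nabla v}\ol\Omega=(\Delta_fv)\,\ol\Omega .
\end{equation}

\subsection{Functional Analysis}

Integrals over $M$, the spaces $L^2_f$ and $H^1_f$, and the $L^2_f$ norm $\|\cdot\|$ all refer to the measure $e^{-f}dV$. Since $M$ is complete, compactly supported functions are dense in $H^1_f$.

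\begin{lem}\label{Lem Hardy}
Every $v\in H^1_f$ satisfies $\int fv^2\le2n\int v^2+4\int|\nabla v|^2$.
\end{lem}
\begin{proof}
If $v$ has compact support, then \eqref{f facts} gives
$$\int(f-n)v^2=2\int v\langle\nabla v,\nabla f\rangle\le\frac12\int fv^2+2\int|\nabla v|^2 .$$
The general case follows by density.
\end{proof}

As $f$ is proper, the inclusion $H^1_f\subset L^2_f$ is compact. Hence $L^2_f$ has an orthonormal basis of smooth real eigenfunctions,
$$\Delta_fw_j=-\mu_jw_j,\qquad0=\mu_0<\mu_1\le\mu_2\le\dots\to\infty .$$
We will use the following cutoff argument. Suppose $v\in L^2_f$ is locally Lipschitz and $v\Delta_fv\ge-\mu v^2$ weakly. Then $\int|\nabla(\zeta v)|^2\le\int(\mu\zeta^2+|\nabla\zeta|^2)v^2$ for compactly supported $\zeta$. Letting $\zeta\to1$ with $\sup|\nabla\zeta|\to0$ gives
\begin{equation}\label{Caccioppoli}
v\in H^1_f,\qquad\int|\nabla v|^2\le\mu\int v^2 .
\end{equation}

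The next barrier has the same form as the one used in \cite{Stolarski}.

\begin{lem}\label{Lem beta}
For every $\mu\ge0$ there are $B$ and $\Lambda>2n+4\mu$ such that $\beta_\mu\doteqdot f^\mu-Bf^{\mu-1}$ satisfies
$$\tfrac12f^\mu\le\beta_\mu\le f^\mu\quad\text{and}\quad(\Delta_f+\mu)\beta_\mu\le0\qquad\text{on }\{f\ge\Lambda\}.$$
\end{lem}
\begin{proof}
We have $\Delta_ff^\kappa=\kappa(n-f)f^{\kappa-1}+\kappa(\kappa-1)f^{\kappa-2}|\nabla f|^2$. By \eqref{f facts}, for some $C_\mu>0$,
$$(\Delta_f+\mu)f^\mu\le C_\mu f^{\mu-1},\qquad(\Delta_f+\mu)f^{\mu-1}\ge f^{\mu-1}-C_\mu f^{\mu-2}.$$
Take $B=2C_\mu$ and $\Lambda$ large.
\end{proof}

\begin{prop}[Eigenfunction growth; compare \cite{CM21}]\label{Prop Growth}
If $w\in L^2_f$ and $\Delta_fw=-\mu w$ with $\mu\ge0$, then $|w|\le C(w)f^\mu$.
\end{prop}
\begin{proof}
We may assume that $w$ is real. Choose $C'>0$ with $w<C'\beta_\mu$ on the compact set $\{f=\Lambda\}$. Let $v=(w-C'\beta_\mu)_+$ on $\{f\ge\Lambda\}$ and $v=0$ elsewhere. Then $0\le v\le|w|$, and \eqref{Caccioppoli} applies to $v$. Lemma \ref{Lem Hardy} gives $\Lambda\int v^2\le(2n+4\mu)\int v^2$, so $v=0$. The same argument applies to $-w$.
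\end{proof}

\subsection{The Fano Fibration}

Let $\mathbb T$ be the compact torus of holomorphic isometries generated by $\xi$. We use the following form of \cite[Theorem 3.1]{SZ24}; for the embedding, see the discussion of polarized Fano fibrations in \cite[Section 2.2]{SZ24}.

\begin{thm}[Sun--Zhang]\label{Thm SZ}
There are diagonal linear actions of $\mathbb T$ on $\C^N$ and $\PP^{N'}$, and a $\mathbb T$-equivariant holomorphic embedding
$$(\pi,\iota):M\to\C^N\times\PP^{N'}$$
onto a closed algebraic subvariety, such that $\iota^*\cl O(1)$ is a positive multiple of $-K_M$ and the components of $\pi$ satisfy
$$\pi_i\circ\phi_s=e^{\lambda_is}\pi_i\qquad\text{with }\lambda_i>0 .$$
\end{thm}

In particular $\pi$ is proper. Define
$$\rho\doteqdot\max_i|\pi_i|^{1/\lambda_i},\qquad D_r\doteqdot\{\rho<r\},\qquad Q_r\doteqdot D_r\times[-r,0).$$
The function $\rho$ is continuous and proper, and $\rho\circ\phi_s=e^s\rho$. The next comparison is the only information about $M$ at infinity that we need.

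\begin{prop}\label{Prop f rho}
We have $C^{-1}(1+\rho)\le f\le C(1+\rho)$ on $M$.
\end{prop}
\begin{proof}
Let $\zeta\ge0$ be a smooth nonincreasing function on $\R$ that vanishes near $+\infty$. Integrating the weighted divergence of $\zeta(f)|\pi_i|^2\nabla f$ gives
$$\int\zeta(f)\,(f-n-2\lambda_i)\,|\pi_i|^2=\int\zeta'(f)\,|\nabla f|^2|\pi_i|^2\le0 .$$
Outside a compact set, $f-n-2\lambda_i\ge1$. Letting $\zeta\nearrow1$, we find that $\pi_i\in L^2_f$. As $\pi_i$ is holomorphic, $\Delta_f\pi_i=-\lambda_i\pi_i$. Proposition \ref{Prop Growth} gives $|\pi_i|\le Cf^{\lambda_i}$, which together with $\inf f>0$ proves the lower bound.

The function $f$ is bounded on $\{\rho\le1\}$. Any other point is $\phi_s(x)$ for some $x$ with $\rho(x)=1$ and some $s>0$. There $\rho=e^s$, and $f\le Ce^s$ by \eqref{f flow}.
\end{proof}

\subsection{The $\Delta_f+1$ Operator}

At the level of potentials, the rescaled flow linearizes to $\Delta_f+1$. We show that all of its nondecaying modes come from symmetries. Let
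$$\cl K\doteqdot\{w\in L^2_f\text{ real}:\ \Delta_fw=-w,\ \xi w=0\}.$$
Let $\cl P$ be the span of the real parts of the holomorphic functions $h\in L^2_f$ that satisfy $h\circ\phi_s=e^{\mu s}h$ for some $\mu\in[0,1]$. We call $\mu$ the weight of $h$. Both spaces consist of sums of eigenfunctions with $\mu_j\le1$, so they have finite dimension.

The following is Futaki's Bochner argument \cite{Futaki88}. Its analogue on Calabi--Yau cones is due to Hein--Sun \cite{HeinSun17}.

\begin{prop}[Geometric eigenmodes]\label{Prop Modes}
A real eigenfunction with eigenvalue $\mu_j<1$ is the real part of a holomorphic function of weight $\mu_j$. If $\mu_j=1$, the same holds after subtracting an element of $\cl K$. For $w\in\cl K$, the vector field $\nabla w$ is real holomorphic and commutes with $\nabla f$.
\end{prop}
\begin{proof}
Let $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$, with adjoints taken with respect to $\ol\omega$ and $\ol\Omega$. On functions, $\Box=-\Delta_f+i\xi$. On $(0,1)$-forms, the Bochner--Kodaira formula and $\Ric(\ol\Omega)=\ol\omega$ give
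$$\Box=(\nabla^{0,1})^*\nabla^{0,1}+1 .$$

The flow of $\xi$ acts orthogonally on each eigenspace. The complexified eigenspace for $\mu\le1$ therefore has a basis of functions $w$ with $\xi w=i\kappa w$, $\kappa\in\R$. After conjugating we may assume $\kappa\ge0$, and if $\kappa=0$ we may take $w$ real. Then $\Box w=(\mu-\kappa)w$, so the form $\bar\partial w\in L^2_f$ satisfies
$$(\nabla^{0,1})^*\nabla^{0,1}\bar\partial w=(\mu-\kappa-1)\bar\partial w .$$
The cutoff argument used for \eqref{Caccioppoli} yields
$$\|\nabla^{0,1}\bar\partial w\|^2\le(\mu-\kappa-1)\|\bar\partial w\|^2 .$$
If $\bar\partial w=0$, then $\Delta w=0$ and $w$ has weight $\mu$. Otherwise $\mu=1$ and $\kappa=0$, so $w\in\cl K$.

For any $w\in\cl K$, the same inequality gives $\nabla^{0,1}\bar\partial w=0$, which says that $\nabla w$ is real holomorphic. Since $\xi$ is Killing and $\xi w=0$, we have $0=[\nabla w,\xi]=J[\nabla w,\nabla f]$.
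\end{proof}

\begin{lem}\label{Lem Auts}
For $w\in\cl K$, the field $\nabla w$ is complete. Its time-one map $\alpha_w$ is a biholomorphism that commutes with every $\phi_s$, and
\begin{equation}\label{alpha rho}
e^{-C\|w\|}\rho\le\rho\circ\alpha_w\le e^{C\|w\|}\rho .
\end{equation}
The function $W_w\doteqdot\int_0^1w\circ\alpha_{sw}\,ds$ satisfies
\begin{equation}\label{W eqns}
\alpha_w^*\ol\omega=\ol\omega+\ddb W_w,\qquad\log\frac{\alpha_w^*\ol\omega^n}{\ol\omega^n}=\nabla_{\nabla f}W_w-W_w .
\end{equation}
If $\|w\|\le1$, then $|W_w|\le C\|w\|f$.
\end{lem}
\begin{proof}
Since $[\nabla w,\nabla f]=0$, the function $\nabla_{\nabla w}\pi_i$ has weight $\lambda_i$. The set $\{\rho=1\}$ is compact and $\cl K$ has finite dimension, so $|\nabla_{\nabla w}\pi_i|\le C\|w\|\rho^{\lambda_i}$ on $\{\rho>0\}$. Apply this to an index that attains the maximum in the definition of $\rho$. It shows that $\log\rho$ is $C\|w\|$-Lipschitz along trajectories in $\{\rho>0\}$. Hence in finite time no trajectory escapes to infinity, reaches $\{\rho=0\}$, or leaves it. This proves completeness and \eqref{alpha rho}.

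By \eqref{Omega}, $\alpha_w^*\ol\Omega=e^{-W_w}\ol\Omega$. Applying $\Ric$ gives the first identity in \eqref{W eqns}. Applying $\cl L_{\nabla f}$ gives $\nabla_{\nabla f}W_w=f\circ\alpha_w-f$, and the second identity follows because $\ol\omega^n=e^f\ol\Omega$. The last claim follows from Propositions \ref{Prop Growth} and \ref{Prop f rho} and from \eqref{alpha rho}.
\end{proof}

Note that $f-n\in\cl K$ and $\alpha_{\sigma(f-n)}=\phi_\sigma$. We abbreviate
$$V_\sigma\doteqdot W_{\sigma(f-n)}=\int_0^\sigma(f\circ\phi_s-n)\,ds .$$

\subsection{The Potential Equation}

Let $\ol\omega(t)$ and $\Delta_t$ be the K\"ahler form and the Laplacian of \eqref{selfsimilar}. For a function $w$ on $M$, set
$$\widehat w(x,t)\doteqdot|t|\,w(\phi_\tau(x)),\qquad\text{so that}\qquad\partial_t\widehat w=(\nabla_{\nabla f}w-w)\circ\phi_\tau .$$
By \eqref{f facts} and Proposition \ref{Prop f rho}, the function $F\doteqdot\widehat f$ satisfies
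\begin{gather}
(\partial_t-\Delta_t)F=-n,\qquad\nabla_{\nabla f}F=|\nabla F|^2_{\ol g(t)}\le F,\label{F eqns}\\
C^{-1}(\rho+|t|)\le F\le C(\rho+|t|).\label{F rho}
\end{gather}

\begin{definition}
A \emph{solution} on a subset of $M\times(-\infty,0)$ is a smooth real function $u$ such that $\omega_u(t)\doteqdot\ol\omega(t)+\ddb u$ is positive and
\begin{equation}\label{MA}
\partial_tu=\log\frac{\omega_u(t)^n}{\ol\omega(t)^n}.
\end{equation}
A \emph{subsolution} is defined in the same way with $\le$ in \eqref{MA}.
\end{definition}

If $u$ is a solution, then $\omega_u(t)$ is a K\"ahler--Ricci flow, and concavity of $\log\det$ gives
\begin{equation}\label{concave}
\partial_tu\le\Delta_tu .
\end{equation}
The difference of a solution and a subsolution satisfies a linear parabolic inequality without zeroth-order term. The comparison principle therefore holds on compact subsets of $M\times(-\infty,0)$.

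\begin{lem}[Symmetries]\label{Lem Symmetries}
Let $u$ be a solution.
\begin{enumerate}
\item For $r>0$, the function $u^r(x,t)\doteqdot r^{-1}u(\phi_{\log r}(x),rt)$ is a solution, with K\"ahler form $r^{-1}\phi_{\log r}^*\omega_u(rt)$. If $u$ is defined on $Q_r$, then $u^r$ is defined on $Q_1$.
\item For $w\in\cl K$ and $h\in\cl P$, the function $u_{w,h}\doteqdot\alpha_w^*u+\widehat{W_w}+h$ is a solution, with K\"ahler form $\alpha_w^*\omega_u(t)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $r^{-1}\phi_{\log r}^*\ol\omega(rt)=\ol\omega(t)$. Since $\alpha_w$ commutes with $\phi_\tau$, the identities \eqref{W eqns} say that $\widehat{W_w}$ is a solution with K\"ahler form $\alpha_w^*\ol\omega(t)$. Add its equation to the pullback of \eqref{MA} by $\alpha_w$. As $h$ is pluriharmonic and independent of $t$, this proves (2).
\end{proof}

\section{Strategy of the Proof of Theorem \ref{Main Thm}}\label{Sect Strategy}

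Two things have to be prevented: an early singularity far from the center of the soliton, and a drift away from the soliton near its center.

We prevent the first by cohomology. A neighborhood of the central fiber $\{\rho=0\}$ is embedded in a smooth projective variety $\cl M$ whose anticanonical bundle is ample on all fibers of a morphism $\Pi:\cl M\to\PP^N$. In a suitable K\"ahler class, every flow on $\cl M$ then exists until $t=0$, whatever its curvature does along the way. The obvious compactification of $M$ may be an orbifold, and resolving it can destroy relative ampleness. We instead pull back $\pi$ by a generic polynomial map.

Away from the center, all we know about such a flow is that its potential is bounded. The following theorem shows that a sufficiently small bound on the potential rules out the drift.

\begin{thm}\label{Thm Regularity}
There are $\epsilon_0,\gamma>0$ with the following property. Let $u$ be a solution on $Q_1$ with $|u|\le\epsilon_0$. Then there is a biholomorphism $\alpha$ of $M$, commuting with every $\phi_s$, such that for all compact $K\subset M$ and $k\in\mathbb N$,
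$$\left\|\,|t|^{-1}(\alpha\circ\phi_{-\tau})^*\omega_u(t)-\ol\omega\,\right\|_{C^k(K)}=O(|t|^\gamma)\qquad\text{as }t\nearrow0 .$$
\end{thm}

The proof is an improvement of flatness. On compact subsets of $\{t<0\}$, the small perturbation theory of Savin \cite{Savin07} and Wang \cite{Wang13} approximates $u$ by a solution of the heat equation. The slowly decaying modes of that solution are removed by Lemma \ref{Lem Symmetries}, so no shooting argument is needed. What remains is to show that $u$ does not concentrate near $t=0$. This scheme follows the one that Chiu--Sz\'ekelyhidi \cite{ChiuSz23} use for singular K\"ahler--Einstein metrics.

The main new analytic ingredient is the nonconcentration estimate. Upper barriers come from \eqref{concave}. The natural lower barrier $-\epsilon F^2$ is not available, because without a Ricci curvature bound $\ol\omega(t)-\epsilon\,\ddb F^2$ need not be positive. We replace it by a Legendre transform of the exact solutions $\widehat{V_\sigma}$. Its Monge--Amp\`ere operator can be computed exactly, and the result involves only first derivatives of $f$.

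\section{Setup}\label{Sect Setup}

\subsection{The Manifold}

The next proposition is proved in Appendix \ref{App Closing}.

\begin{prop}\label{Prop Manifold}
There are a smooth projective variety $\cl M$ of dimension $n$, a morphism $\Pi:\cl M\to\PP^N$, a positive multiple $\chi$ of $\Pi^*\omega_{FS}$, a volume form $\Omega$ on $\cl M$, and a holomorphic open embedding $D_3\subset\cl M$ such that:
\begin{enumerate}
\item $\omega_1\doteqdot\chi+\Ric(\Omega)$ is a K\"ahler form, and
\item on $D_3$ we have $\chi=\ddb\psi_0$ for a smooth function $\psi_0\ge0$ whose zero set is $\{\rho=0\}$.
\end{enumerate}
\end{prop}

Fix these data. On $D_3$ write $\Omega=e^{-m}\ol\Omega$, so that $\Ric(\Omega)=\ol\omega+\ddb m$. Let $C_0=\max_{\{\rho\le2\}}f$. By compactness, we can choose $A\ge1$ and then $r_1\in(0,1)$ such that
\begin{equation}\label{choice A}
A\psi_0\ge C_0+5\ \text{ on }\{1\le\rho\le2\},\qquad A\psi_0\le\tfrac12\ \text{ on }D_{r_1}.
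\end{equation}
For $t\in[-1,0)$, define the reference forms
$$\chi_t\doteqdot A\chi+|t|\Ric(\Omega)=(A-|t|)\chi+|t|\omega_1 .$$
They are bounded above uniformly in $t$, and $\chi_t\ge|t|\omega_1$. We only consider initial times $t_0\in[-1,0)$ so close to $0$ that
\begin{equation}\label{choice t0}
|t_0|\max_{\{\rho\le2\}}|m|\le\frac12,\qquad\int_{t_0}^0\max_{\cl M}\left|\log\frac{\chi_t^n}{\Omega}\right|dt\le1 .
\end{equation}

\subsection{The Initial Data}

For $t\in[-1,0)$, let
$$\Psi(t)\doteqdot|t|\int_0^\tau f\circ\phi_s\,ds=|t|(V_\tau+n\tau).$$
Since $\phi_\tau^*\ol\Omega=e^{-V_\tau}\ol\Omega$, and by \eqref{f flow},
\begin{equation}\label{Psi}
\begin{gathered}
\ol\omega(t)=|t|\ol\omega+\ddb\Psi,\qquad0\le\Psi\le f,\\
\partial_t\Psi=f\circ\phi_\tau-V_\tau-n\tau=\log\frac{\ol\omega(t)^n}{\ol\Omega}.
\end{gathered}
\end{equation}
On $D_3$ put
$$\ol\psi(t)\doteqdot\Psi(t)-A\psi_0-|t|m .$$
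Then \eqref{Psi} becomes
\begin{equation}\label{psibar}
\chi_t+\ddb\ol\psi=\ol\omega(t),\qquad\partial_t\ol\psi=\log\frac{\ol\omega(t)^n}{\Omega}.
\end{equation}
For $t\in[t_0,0)$, \eqref{choice A} and \eqref{choice t0} imply
\begin{equation}\label{psibar bounds}
\ol\psi\ge-1\text{ on }D_{r_1},\qquad\ol\psi\le-\tfrac92\text{ on }\{1\le\rho\le2\},\qquad\ol\psi\le C_0+\tfrac12\text{ on }D_2 .
\end{equation}

Let $\widetilde{\max}$ be a regularized maximum \cite[Lemma I.5.18]{Demailly}. It is a smooth convex function of two variables, nondecreasing in each, that commutes with adding the same constant to both. It lies between $\max$ and $\max+1$, and it equals $\max$ when its arguments differ by at least $1$. Define
$$\psi_*\doteqdot\begin{cases}\widetilde{\max}\big(\ol\psi(t_0),-3\big)&\text{on }D_2,\\-3&\text{on }\cl M\setminus D_1 .\end{cases}$$

\begin{lem}\label{Lem Initial}
The function $\psi_*$ is smooth, and $\chi_{t_0}+\ddb\psi_*$ is a K\"ahler form on $\cl M$. Moreover $-3\le\psi_*\le C_0+2$, and $\psi_*\ge\ol\psi(t_0)$ on $D_2$ with equality on $D_{r_1}$.
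\end{lem}
\begin{proof}
By \eqref{psibar bounds}, the two definitions agree on $D_2\setminus D_1$ and the stated bounds hold. By convexity, $\chi_{t_0}+\ddb\psi_*$ dominates a convex combination of $\ol\omega(t_0)$ and $\chi_{t_0}$ at each point of $D_2$. Elsewhere it equals $\chi_{t_0}$.
\end{proof}

\subsection{The Flow}

The K\"ahler--Ricci flow on a closed manifold exists for as long as its cohomology class remains K\"ahler \cite{TianZhang06}. A flow that starts in $[\chi_{t_0}]$ has class $[\chi_t]$ at time $t$, so it exists on $[t_0,0)$. We may write it as
\begin{equation}\label{global MA}
\omega(t)=\chi_t+\ddb\psi,\qquad\partial_t\psi=\log\frac{\omega(t)^n}{\Omega}.
\end{equation}
By \eqref{psibar}, the function
\begin{equation}\label{def u}
u\doteqdot\psi-\ol\psi
\end{equation}
is then a solution on $D_3\times[t_0,0)$ with $\omega_u(t)=\omega(t)$.

\section{Barriers and Preliminary Estimates}\label{Sect Barriers}

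\subsection{Barriers up to the Singular Time}

For $\theta\in(0,1]$, define on $M\times[-\theta,0)$
$$F_\theta\doteqdot F+(n+1)(t+\theta).$$
By \eqref{F rho} there is $C_1\ge1$, independent of $\theta$, with
\begin{equation}\label{Ftheta}
C_1^{-1}(\rho+\theta)\le F_\theta\le C_1(\rho+\theta).
\end{equation}
By \eqref{F eqns} we have $(\partial_t-\Delta_t)F_\theta=1$, and therefore
\begin{equation}\label{supersolution}
(\partial_t-\Delta_t)F_\theta^2=2F_\theta-2|\nabla F|^2_{\ol g(t)}\ge0 .
\end{equation}
This gives the upper barrier. The next lemma gives the lower one.

\begin{lem}\label{Lem Subsolution}
For $\epsilon>0$ and $\theta\in(0,1]$, the function
$$b(x,t)\doteqdot\min_{\sigma\in\R}\left\{\int_0^\sigma F_\theta(\phi_s(x),t)\,ds+\frac{\sigma^2}{4\epsilon}\right\}$$
is a subsolution on $M\times[-\theta,0)$. It satisfies $b\ge-\epsilon F_\theta^2$ everywhere, and $b\le-\frac13\epsilon F_\theta^2$ wherever $\epsilon F_\theta\le\frac12$.
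\end{lem}
\begin{proof}
Denote the expression in braces by $S(x,t,\sigma)$, and let $q=|\nabla F|^2_{\ol g(t)}\circ\phi_\sigma$. By \eqref{F eqns},
$$\partial_\sigma S=F_\theta\circ\phi_\sigma+\frac\sigma{2\epsilon},\qquad\partial_\sigma^2S=q+\frac1{2\epsilon}.$$
So $S$ has a unique minimizer $\sigma=\sigma(x,t)$, which is smooth by the implicit function theorem. At the minimizer,
\begin{equation}\label{sigma}
\sigma=-2\epsilon F_\theta\circ\phi_\sigma\le-2\epsilon q\le0 .
\end{equation}

Since $F_\theta=(F-n|t|)+t+(n+1)\theta$, we can also write
\begin{equation}\label{S}
S=\widehat{V_\sigma}+\sigma\big(t+(n+1)\theta\big)+\frac{\sigma^2}{4\epsilon}.
\end{equation}
For fixed $\sigma$, Lemma \ref{Lem Symmetries} shows that $\widehat{V_\sigma}$ is a solution with K\"ahler form $\phi_\sigma^*\ol\omega(t)$. In the formulas below, derivatives of $S$ and pullbacks by $\phi_\sigma$ are computed with $\sigma$ fixed and then evaluated at $\sigma(x,t)$. Differentiating the relation $\partial_\sigma S=0$ gives
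$$\ddb b=\ddb S-\frac{i\partial(\partial_\sigma S)\wedge\bar\partial(\partial_\sigma S)}{\partial_\sigma^2S}.$$
Consequently
\begin{equation}\label{reduction}
\omega_b(t)=\phi_\sigma^*\ol\omega(t)-\frac{\phi_\sigma^*(i\partial F\wedge\bar\partial F)}{q+\frac1{2\epsilon}}.
\end{equation}
The numerator is a nonnegative form of rank at most one, and its trace with respect to $\phi_\sigma^*\ol\omega(t)$ is $q$. Hence $\omega_b(t)>0$ and
$$\omega_b(t)^n=\frac{\phi_\sigma^*\ol\omega(t)^n}{1+2\epsilon q}.$$
Now \eqref{S} and \eqref{sigma} give
$$\partial_tb=\partial_tS=\log\frac{\phi_\sigma^*\ol\omega(t)^n}{\ol\omega(t)^n}+\sigma=\log\frac{\omega_b(t)^n}{\ol\omega(t)^n}+\log(1+2\epsilon q)+\sigma\le\log\frac{\omega_b(t)^n}{\ol\omega(t)^n}.$$
Thus $b$ is a subsolution.

For $s\le0$, \eqref{f flow} implies $e^sF_\theta\le F_\theta\circ\phi_s\le F_\theta$. As the minimizer is nonpositive,
$$b\ge\sigma F_\theta+\frac{\sigma^2}{4\epsilon}\ge-\epsilon F_\theta^2 .$$
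If $\epsilon F_\theta\le\frac12$, then evaluating $S$ at $\sigma=-\epsilon F_\theta$ gives
$b\le(\frac14-e^{-1/2})\epsilon F_\theta^2\le-\frac13\epsilon F_\theta^2$.
\end{proof}

\begin{remark}
The positivity of $\omega_b$ is an instance of Kiselman's minimum principle \cite{Kiselman78}. As in a K\"ahler reduction, formula \eqref{reduction} shrinks the metric only along the complex line spanned by $\nabla f$. This is why no curvature term appears.
\end{remark}

\begin{prop}[Nonconcentration]\label{Prop Nonconcentration}
There are $c,C>0$ with the following property. Let $r,\theta\in(0,1]$ and $\epsilon>0$, and let $u$ be a solution on $\{\rho\le r\}\times[-\theta,0)$. Let $\Gamma$ be the part of this set where $t=-\theta$ or $\rho=r$.
\begin{enumerate}
\item If $u\le\epsilon(\rho+\theta)^2$ on $\Gamma$, then $u\le C\epsilon(\rho+\theta)^2$ everywhere.
\item If $\epsilon\le c$ and $u\ge-\epsilon(\rho+\theta)^2$ on $\Gamma$, then $u\ge-C\epsilon(\rho+\theta)^2$ everywhere.
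\end{enumerate}
\end{prop}
\begin{proof}
We apply the maximum principle on the compact sets $\{\rho\le r\}\times[-\theta,t']$ with $t'<0$. In case (1), \eqref{concave}, \eqref{Ftheta} and \eqref{supersolution} give $u\le C_1^2\epsilon F_\theta^2$.

In case (2), take $c=(12C_1^3)^{-1}$ and let $b$ be the subsolution of Lemma \ref{Lem Subsolution} with parameter $3C_1^2\epsilon$. On the given set $F_\theta\le2C_1$, so $b\le-C_1^2\epsilon F_\theta^2\le u$ on $\Gamma$. Hence $u\ge b\ge-3C_1^2\epsilon F_\theta^2$ everywhere. Both claims follow with $C=3C_1^4$.
\end{proof}

\subsection{Estimates for the Closed Flow}

\begin{prop}\label{Prop Small}
Let $\psi$ solve \eqref{global MA} with $\psi(t_0)=\psi_*$, and define $u$ by \eqref{def u}. There is a constant $C_2$, depending on the data of Section \ref{Sect Setup} but not on $t_0$, such that
$$0\le u\le C_2|t_0|^2\qquad\text{on }Q_{|t_0|}.$$
\end{prop}
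\begin{proof}
At a spatial maximum of $\psi$ we have $\partial_t\psi\le\log(\chi_t^n/\Omega)$, and the reverse inequality holds at a minimum. By Lemma \ref{Lem Initial} and \eqref{choice t0},
$$-4\le\psi\le C_0+3\qquad\text{on }\cl M\times[t_0,0).$$
Together with \eqref{psibar bounds}, this gives $u>0$ on $\{\rho=1\}$. Lemma \ref{Lem Initial} gives $u\ge0$ on $\{\rho\le1\}$ at time $t_0$. Comparison with the zero solution shows that $u\ge0$ on $\{\rho\le1\}\times[t_0,0)$.

On the same set, $u\le C'\doteqdot C_0+4+A\max_{\{\rho\le1\}}\psi_0$. Moreover $u(t_0)=0$ on $D_{r_1}$. Thus Proposition \ref{Prop Nonconcentration}(1) applies with $r=1$, $\theta=|t_0|$ and $\epsilon=C'r_1^{-2}$. Since $\rho+\theta\le2|t_0|$ on $Q_{|t_0|}$, the upper bound follows.
\end{proof}

\section{Improvement of $C^0$ Bounds}\label{Sect Improve}

In this section we prove Theorem \ref{Thm Regularity}. Let $\mu_*$ be the smallest of the eigenvalues $\mu_j$ that exceed $1$. Fix
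$$1<a<\min\{\mu_*,2\},\qquad0<\gamma<a-1 .$$
Constants may now depend on $a$ and $\gamma$ as well.

\subsection{The Linearized Equation}

\begin{lem}\label{Lem Linear}
There is a constant $C_3$ with the following property. If $\partial_tv=\Delta_tv$ and $|v|\le1$ on $D_1\times(-1,0)$, then there are $h\in\cl P$ and $w\in\cl K$ with $\|h\|+\|w\|\le C_3$ and
$$|v-h-\widehat w|\le C_3(\rho+|t|)^a\qquad\text{on }\{\rho\le\tfrac12\}\times(-1,0).$$
\end{lem}
\begin{proof}
Define $\tilde v$ by $v(x,t)=\tilde v(\phi_\tau(x),\tau)$. Then $\partial_\tau\tilde v=\Delta_f\tilde v$ on $\{\rho<e^\tau\}$ for $\tau>0$. Choose $C'$ with $\rho\le C'f$, and let $\zeta=\zeta_0(2C'e^{-\tau}f)$, where $\zeta_0$ is a smooth cutoff equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. By \eqref{f facts}, the quantities $\partial_\tau\zeta$, $|\nabla\zeta|$ and $\Delta_f\zeta$ are uniformly bounded. They are supported in $\{f\ge ce^\tau\}$, a set of weighted measure at most $Ce^{-6\tau}$ because $\int f^6<\infty$.

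The function $y=\zeta\tilde v$ has compact support at each time, and
$$\cl E\doteqdot(\partial_\tau-\Delta_f)y=\tilde v\,(\partial_\tau\zeta+\Delta_f\zeta)-2\div_f(\tilde v\nabla\zeta),$$
where $\div_fZ=\div Z-\langle\nabla f,Z\rangle$. Integration by parts gives
\begin{equation}\label{error}
\left|\int\cl E\,z\right|\le Ce^{-3\tau}\|z\|_{H^1_f}\qquad\text{for all }z\in H^1_f .
\end{equation}
Write $y=\sum_{\mu_j\le1}y_j(\tau)w_j+y^\perp$. By \eqref{error}, $|y_j'+\mu_jy_j|\le Ce^{-3\tau}$. Hence $y_j=c_je^{-\mu_j\tau}+O(e^{-3\tau})$ with $|c_j|\le C$. Since $\|\nabla y^\perp\|^2\ge\mu_*\|y^\perp\|^2$ and $a<\mu_*$, Young's inequality gives
$$\frac12\frac d{d\tau}\|y^\perp\|^2\le-\|\nabla y^\perp\|^2+Ce^{-3\tau}\|\nabla y^\perp\|\le-a\|y^\perp\|^2+Ce^{-6\tau}.$$
Thus $p\doteqdot\sum_{\mu_j\le1}c_je^{-\mu_j\tau}w_j$ satisfies
\begin{equation}\label{L2 decay}
\|y-p\|\le Ce^{-a\tau}.
\end{equation}
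By Proposition \ref{Prop Modes}, $p(\phi_\tau(x),\tau)=h(x)+\widehat w(x,t)$ for some $h\in\cl P$ and $w\in\cl K$ of bounded norm.

It remains to make \eqref{L2 decay} pointwise. Let $\Lambda$ and $\beta_a$ be given by Lemma \ref{Lem beta} with $\mu=a$. Fix $\tau_1>1$ such that $\zeta=1$ on $\{f\le2\Lambda\}$ whenever $\tau\ge\tau_1-1$. Interior parabolic estimates on this compact set and \eqref{L2 decay} give
$$|\tilde v-p|\le Ce^{-a\tau}\qquad\text{on }\{f\le\Lambda\},\quad\tau\ge\tau_1 .$$
By Propositions \ref{Prop Growth} and \ref{Prop f rho}, we also have $|\tilde v-p|\le C$ on $\{\rho\le\frac12e^\tau\}$ for all $\tau>0$.

On the region $\{f\ge\Lambda,\ \rho\le\frac12e^\tau,\ \tau\ge\tau_1\}$, the function $e^{-a\tau}\beta_a$ is a supersolution of $\partial_\tau-\Delta_f$. It is at least $ce^{-a\tau}$ where $f=\Lambda$, and at least $c$ where $\rho=\frac12e^\tau$ or $\tau=\tau_1$. The region has compact time slices, so the maximum principle gives $|\tilde v-p|\le Ce^{-a\tau}\beta_a$ there. Combining these bounds and using $\inf f>0$, we obtain
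$$|\tilde v-p|\le C(e^{-\tau}f)^a\qquad\text{on }\{\rho\le\tfrac12e^\tau\},\quad\tau>0 .$$
In the original variables this reads $|v-h-\widehat w|\le CF^a$. Now apply \eqref{F rho}.
\end{proof}

\subsection{Passing to a Smaller Scale}

\begin{prop}\label{Prop Improve}
There are $\theta\in(0,\frac12)$ and $\epsilon_0>0$ with the following property. If $0<\epsilon\le\epsilon_0$ and $u$ is a solution on $Q_1$ with $|u|\le\epsilon$, then there are $w\in\cl K$ and $h\in\cl P$ with $\|w\|+\|h\|\le C_3\epsilon$ such that $u_{w,h}$ is defined on $Q_\theta$ and
$$|u_{w,h}|\le\theta^{1+\gamma}\epsilon\qquad\text{on }Q_\theta .$$
\end{prop}
\begin{proof}
Let $\theta\in(0,\frac12)$ be arbitrary for the moment. The constants $C$ and $C_4$ below do not depend on it. Suppose that no $\epsilon_0$ works for this $\theta$. Then the conclusion fails for a sequence of solutions $u_i$ with $|u_i|\le\epsilon_i\to0$.

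By Proposition \ref{Prop Interior}, a subsequence of $u_i/\epsilon_i$ converges smoothly on compact subsets of $D_1\times(-1,0)$ to a function $v$. Dividing \eqref{MA} by $\epsilon_i$ shows that $\partial_tv=\Delta_tv$, and clearly $|v|\le1$. Take $h$ and $w$ from Lemma \ref{Lem Linear}, and set
$$u_i'\doteqdot(u_i)_{-\epsilon_iw,-\epsilon_ih}=\alpha_{-\epsilon_iw}^*u_i+\widehat{W_{-\epsilon_iw}}-\epsilon_ih .$$
By Lemma \ref{Lem Auts} and \eqref{F rho}, for large $i$ this is a solution on $\{\rho\le\frac12\}\times[-1,0)$, and there
\begin{equation}\label{lateral}
|u_i'|\le C\epsilon_i .
\end{equation}

Locally uniformly, $\alpha_{-\epsilon_iw}\to\mathrm{Id}$ and $W_{-\epsilon_iw}/\epsilon_i\to-w$. Hence $u_i'/\epsilon_i\to v-h-\widehat w$ uniformly on the compact set $\{\rho\le\frac12\}\times\{-\theta\}$. For large $i$, on this set,
\begin{equation}\label{bottom}
|u_i'|\le2C_3\epsilon_i(\rho+\theta)^a\le2C_3\epsilon_i\theta^{a-2}(\rho+\theta)^2 .
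\end{equation}
Since $\theta^{a-2}\ge1$, the bounds \eqref{lateral} and \eqref{bottom} show that
$$|u_i'|\le C\epsilon_i\theta^{a-2}(\rho+\theta)^2$$
on the set $\Gamma$ of Proposition \ref{Prop Nonconcentration} with $r=\frac12$. The coefficient tends to $0$ as $i\to\infty$, so both parts of that proposition apply for large $i$. We conclude that
$$|u_i'|\le C_4\epsilon_i\theta^a\qquad\text{on }Q_\theta .$$
If $\theta$ is chosen at the outset so that $C_4\theta^a\le\theta^{1+\gamma}$, this contradicts the choice of the $u_i$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm Regularity}}

\begin{proof}[Proof of Theorem \ref{Thm Regularity}]
Let $u_0=u$. Suppose that $u_j$ is a solution on $Q_1$ with
\begin{equation}\label{decay}
|u_j|\le\epsilon_0\theta^{j\gamma}.
\end{equation}
Proposition \ref{Prop Improve} provides $w^{(j)}$ and $h^{(j)}$ with $\|w^{(j)}\|\le C_3\epsilon_0\theta^{j\gamma}$. Define $u_{j+1}=\big((u_j)_{w^{(j)},h^{(j)}}\big)^\theta$. By Lemma \ref{Lem Symmetries}, this is a solution on $Q_1$ that satisfies \eqref{decay} with $j+1$ in place of $j$. The same lemma shows inductively that
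\begin{equation}\label{iterated}
\omega_{u_j}(t)=\theta^{-j}\big(\alpha^{(j)}\circ\phi_{j\log\theta}\big)^*\omega_u(\theta^jt),\qquad\alpha^{(j)}\doteqdot\alpha_{w^{(0)}}\circ\dots\circ\alpha_{w^{(j-1)}}.
\end{equation}

The inverse of $\alpha^{(j)}$ is the time-$j$ map of the holomorphic vector field that equals $-\nabla w^{(i)}$ during the time interval $[i,i+1]$. By \eqref{alpha rho}, all forward and backward trajectories through a given compact set stay in a fixed compact set. On that set, each $C^k$ norm of the field is $O(\theta^{i\gamma})$. Therefore the maps $\alpha^{(j)}$ and their inverses converge smoothly on compact sets. The limit $\alpha$ is a biholomorphism that commutes with every $\phi_s$, and
\begin{equation}\label{alpha rate}
(\alpha^{(j)})^{-1}\circ\alpha=\mathrm{Id}+O(\theta^{j\gamma})
\end{equation}
in every $C^k$ norm on compact sets.

Given a compact set $K$, let $K'$ be a compact neighborhood of it. Choose $s_0\in(0,\frac12)$ with $s_0\max_{K'}\rho\le\frac12$. For $|t|\le s_0$, choose $j\ge0$ such that $s\doteqdot\theta^{-j}|t|\in(\theta s_0,s_0]$. Evaluating \eqref{iterated} at time $-s$ and pulling back by $\phi_{\log s}$ gives, on $K'$,
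$$|t|^{-1}\big(\alpha^{(j)}\circ\phi_{-\tau}\big)^*\omega_u(t)=\ol\omega+s^{-1}\phi_{\log s}^*\,\ddb u_j(\cdot,-s).$$
Apply Proposition \ref{Prop Interior} on $\{\rho\le\frac12\}\times[-s_0,-\theta s_0]$. By \eqref{decay}, the last term is $O(\theta^{j\gamma})=O(|t|^\gamma)$ in every $C^k(K')$ norm as $t\nearrow0$. By \eqref{alpha rate}, replacing $\alpha^{(j)}$ with $\alpha$ produces an error of the same order on $K$.
\end{proof}

\section{Proof of Theorem \ref{Main Thm}}\label{Sect Proof}

\begin{proof}[Proof of Theorem \ref{Main Thm}]
Choose $t_0$ satisfying \eqref{choice t0} and $C_2|t_0|\le\epsilon_0/2$. Put $r=|t_0|$ and $\eta=\epsilon_0r/2$. Let $\psi$ solve \eqref{global MA} with $\psi(t_0)=\psi_*$. Let $\psi'$ be any solution of \eqref{global MA} with $|\psi'(t_0)-\psi_*|<\eta$, and let $G(t)$ be its metric. It suffices to prove the conclusions for every such $G(t)$, since $\psi'=\psi$ is allowed.

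The maximum principle gives $|\psi'-\psi|\le\eta$ for all $t\in[t_0,0)$. By Proposition \ref{Prop Small}, the solution $u'=\psi'-\ol\psi$ satisfies $|u'|\le\epsilon_0r$ on $Q_r$. So Theorem \ref{Thm Regularity} applies to $(u')^r$ and yields a biholomorphism $\alpha$. Define
$$U\doteqdot D_1\subset\cl M,\qquad\Phi_t\doteqdot\phi_\tau\circ\alpha^{-1}|_U .$$
Statement (1) is clear. Statement (2) holds because $\rho\circ\alpha\circ\phi_{-\tau}=|t|\,\rho\circ\alpha$. The K\"ahler form of $(u')^r$ is $r^{-1}\phi_{\log r}^*\omega_{u'}(rt)$, so the estimate of Theorem \ref{Thm Regularity} at time $t/r$ is statement (3). As $\ol g$ is not flat, (3) shows that the curvature of $G(t)$ is unbounded as $t\nearrow0$.

For (4), we use the theorem of Collins--Tosatti \cite{CT15}: at a finite singular time, the curvature stays locally bounded outside the null locus of the limiting class. Here that class is $A[\chi]$. Its null locus is the union of the positive-dimensional irreducible subvarieties $Z$ with $\int_Z\chi^{\dim Z}=0$, or equivalently with $\dim\Pi(Z)<\dim Z$. No point of such a $Z$ is isolated in its fiber.

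Finally, let $t_j\nearrow0$ and $p_\infty\in M$, and put $p_j=\Phi_{t_j}^{-1}(p_\infty)$ for large $j$. For $t<0$ let $t'=|t_j|t$. Then $\Phi_{t'}=\phi_\tau\circ\Phi_{t_j}$, and so
$$(\Phi_{t_j}^{-1})^*\big(|t_j|^{-1}G(t')\big)=|t|\,\phi_\tau^*\Big(|t'|^{-1}(\Phi_{t'}^{-1})^*G(t')\Big).$$
By (2) and (3), the right side converges to $\ol g(t)$ with all spatial derivatives, uniformly on compact subsets of $M\times(-\infty,0)$. The time derivatives converge as well, by the Ricci flow equation. This is the asserted Cheeger--Gromov convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Main Cor}]
Write $M=\R^k\times M_1\times\dots\times M_l$ with $M_i$ irreducible and nonflat. The Hessian of $f$ has no mixed terms, so each $M_i$ is a shrinker. By the Berger--Simons classification \cite[Chapter 10]{Besse87}, a factor whose holonomy is not $SO(\dim M_i)$ is K\"ahler or Einstein. On an Einstein shrinker, $\nabla^2f$ is a constant multiple of the metric. If that constant is nonzero, the manifold is Euclidean \cite{Tashiro65}. If it is zero, the manifold is compact by Myers' theorem.

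Thus each $M_i$ is compact, asymptotically conical, or noncompact and K\"ahler. In each case it is the blow-up limit of a closed Ricci flow along every sequence of times tending to the singular time. This holds by \eqref{selfsimilar}, by \cite[Theorem 1.1]{Stolarski}, and by Theorem \ref{Main Thm}, respectively. Translate the singular times to $0$, restrict to a common time interval, and take the product of these flows with a flat $k$-torus.
\end{proof}

\appendix

\section{Closing Up Fano Fibrations}\label{App Closing}

We construct $\cl M$ as the fiber product of $\pi$ with a generic section of a vector bundle over $\PP^N$. The same device is used to resolve orbital degeneracy loci in \cite{BFMT20}.

\begin{proof}[Proof of Proposition \ref{Prop Manifold}]
Regard $M$ as a subvariety of $\C^N\times\PP^{N'}$ by Theorem \ref{Thm SZ}. Approximating $\xi$ by a rational element of the Lie algebra of $\mathbb T$, we find a circle in $\mathbb T$ that acts on $\C^N$ with positive integer weights $d_1,\dots,d_N$. Its complexification $\C^*$ acts on $\C^N\times\PP^{N'}$ and preserves $M$. Let $\C^*$ act on $\C^{N+1}$ by scalars. The quotient
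$$E\doteqdot\big((\C^{N+1}\setminus\{0\})\times\PP^{N'}\big)/\C^*$$
is the projectivization of a sum of line bundles over $\PP^N$, so it is projective.

Let $P=(P_1,\dots,P_N)$, where $P_i$ is a homogeneous polynomial of degree $d_i$ in $x=(x_0,\dots,x_N)$. The map $P:\C^{N+1}\to\C^N$ is equivariant. Therefore
$$\cl M_P\doteqdot\{[x,z]\in E:\ (P(x),z)\in M\}$$
is a closed algebraic subset of $E$. Let $\Pi:\cl M_P\to\PP^N$ be the projection. Over the chart $\{x_j=1\}\cong\C^N$, the set $\cl M_P$ is the zero set of
$$H_j:\C^N\times M\to\C^N,\qquad H_j(x,p)=P(x)-\pi(p).$$

Adding $(c_1x_j^{d_1},\dots,c_Nx_j^{d_N})$ to $P$ adds the constant vector $(c_1,\dots,c_N)$ to $H_j$. By the theorems of Sard and Fubini, for almost every $P$ the origin is a regular value of all the maps $H_0,\dots,H_N$. For such $P$, the set $\cl M_P$ is smooth of dimension $n$. Its normal bundle in $\C^N\times M$ is trivial, so over each chart its canonical bundle is the pullback of $K_M$.

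Each fiber of $\Pi$ is a fiber of $\pi$, and $-K_M$ is ample on the latter by Theorem \ref{Thm SZ}. Hence $-K_{\cl M_P}$ is $\Pi$-ample, and $\Pi^*\cl O(\ell)-K_{\cl M_P}$ is ample for some $\ell>0$ \cite[Theorem 1.7.8 and Proposition 1.7.10]{Lazarsfeld04}. Let $\chi=\ell\,\Pi^*\omega_{FS}$, with $\omega_{FS}\in2\pi c_1(\cl O(1))$. By the $\partial\bar\partial$-lemma there is a volume form $\Omega$ for which $\chi+\Ric(\Omega)$ is K\"ahler. This proves (1), for any choice of Fubini--Study form.

For (2), choose $P$ as above and close to $(x_0^{d_1-1}x_1,\dots,x_0^{d_N-1}x_N)$. The latter map is the identity on the chart $\{x_0=1\}$. So $P$ has a zero in this chart at which its differential is invertible. After a linear change of the homogeneous coordinates that fixes $x_0$, this zero is the origin of the chart. Then $P$ maps a ball $B$ about the origin biholomorphically onto a neighborhood of $0\in\C^N$, and the projection $(x,p)\mapsto p$ is a biholomorphism
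$$\Pi^{-1}(B)\longrightarrow\pi^{-1}(P(B)).$$
The target contains $D_r$ for some $r>0$, and $\phi_{\log(r/3)}$ maps $D_3$ onto $D_r$. This gives the embedding $D_3\subset\cl M_P$. With $\omega_{FS}$ standard in the new coordinates, the function
$$\psi_0=\ell\log\big(1+|x_1|^2+\dots+|x_N|^2\big)$$
is a potential for $\chi$ on $D_3$. It vanishes exactly where $\pi=0$.

It remains to pass to a connected component. Two points of $D_3$ are joined by a path in $M$. For large $s$, the map $\phi_{-s}$ moves this path into $D_3$, and the backward trajectories of the two endpoints never leave $D_3$. So $D_3$ is connected. We let $\cl M$ be the component of $\cl M_P$ that contains it.
\end{proof}

\section{Interior Estimates for Small Solutions}\label{App Interior}

We use the following case of Wang's parabolic version \cite{Wang13} of Savin's small perturbation theorem \cite{Savin07}. Here $P_r=B_r\times(-r^2,0]\subset\R^d\times\R$, and $C^{2,1/2}$ denotes the parabolic H\"older space.

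\begin{thm}[Savin, Wang]\label{Thm Savin}
Let $\cl F(X,x,t)$ be a continuous function of a symmetric matrix $X$ and of $(x,t)\in P_1$. Assume that $\cl F$ is nondecreasing in $X$ and that $\cl F(0,x,t)=0$. Assume also that, on $\{|X|\le\delta\}$, it is uniformly elliptic and bounded in $C^2$. Then there is $\epsilon>0$, depending only on $d$, $\delta$, and these ellipticity and $C^2$ bounds, such that every viscosity solution of $\partial_tu=\cl F(D^2u,x,t)$ on $P_1$ with $|u|\le\epsilon$ satisfies $\|u\|_{C^{2,1/2}(P_{1/2})}\le\delta$.
\end{thm}

\begin{prop}\label{Prop Interior}
For each compact $Z\subset D_1\times(-1,0)$ there are constants $\epsilon_Z>0$ and $C_{Z,k}$ such that every solution on $Q_1$ with $|u|\le\epsilon_Z$ satisfies
$$\|u\|_{C^k(Z)}\le C_{Z,k}\sup_{Q_1}|u|\qquad\text{for all }k\in\mathbb N .$$
\end{prop}
\begin{proof}
By a finite covering, it suffices to work on a small parabolic cylinder in a holomorphic chart, with compact closure in $D_1\times(-1,0)$. There $\ol\omega(t)$ is smooth and uniformly positive. Let $X^{1,1}$ be the $(1,1)$-form that a real Hessian $X$ determines. For $L\ge1$ define
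$$\cl F_L(X,x,t)=\max\left\{\log\frac{(\ol\omega(t)+X^{1,1})^n}{\ol\omega(t)^n},\,-L\right\}$$
if $\ol\omega(t)+X^{1,1}>0$, and $\cl F_L=-L$ otherwise. These operators are continuous and nondecreasing in $X$. For some $\delta>0$ independent of $L$, they all agree on $\{|X|\le\delta\}$, and there they are smooth and uniformly elliptic.

A given solution $u$ is smooth on the closed cylinder, so it solves $\partial_tu=\cl F_L(D^2u,x,t)$ for large $L$. After a parabolic rescaling, Theorem \ref{Thm Savin} applies with a threshold independent of $L$. On a smaller cylinder it gives a uniform $C^{2,1/2}$ bound and the uniform positivity of $\omega_u$. Differentiating \eqref{MA} and applying Schauder estimates, we then bound all higher derivatives.

Finally, \eqref{MA} can be read as the linear equation
$$\partial_tu=\int_0^1\tr_{\ol\omega(t)+s\,\ddb u}(\ddb u)\,ds .$$
It is uniformly parabolic, and all derivatives of its coefficients are now bounded. Linear interior estimates give the claim.
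\end{proof}

\section{Constants}\label{App Constants}

The parameters are fixed in the following order.
\begin{itemize}
\item The shrinker and the embedding of Theorem \ref{Thm SZ} determine $\rho$, $\cl P$, $\cl K$, $\mu_*$, $C_0$ and $C_1$.
\item The exponents $a\in(1,\min\{\mu_*,2\})$ and $\gamma\in(0,a-1)$ determine $C_3$ and $C_4$.
\item The scale $\theta$ satisfies $C_4\theta^a\le\theta^{1+\gamma}$. Proposition \ref{Prop Improve} then provides $\epsilon_0$.
\item The data $\cl M,\Pi,\chi,\Omega$ come from Proposition \ref{Prop Manifold}. They determine $A$, then $r_1$, and then $C_2$.
\item The initial time $t_0$ satisfies \eqref{choice t0} and $C_2|t_0|\le\epsilon_0/2$.
\item The size of the admissible perturbations is $\eta=\epsilon_0|t_0|/2$.
\end{itemize}

\end{document}
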